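# Log canonical threefolds are of dense F-pure type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hara–Watanabe conjecture in dimension three: every log canonical threefold is of dense $F$-pure type. This was known when the non-klt points are isolated. We also prove that every surface of Calabi–Yau type is of dense globally $F$-split type, which Gongyo and Takagi left open. In all dimensions, we show that $F$-purity of a reduction modulo a large prime is detected at the generic points of the log canonical centres. The required primes come from a norm of a Frobenius trace, following Cantoral Farfán, Li, Mantovan, Pries and Tang.

## 1. Introduction

Let $Y$ be a normal variety over a perfect field of characteristic $p$, and let $\Delta\ge0$ be a $\mathbb Q$-divisor. The pair $(Y,\Delta)$ is *globally sharply $F$-split* (for short, *split*) if
$$\mathcal O_Y\to F^e_*\mathcal O_Y(\lceil (p^e-1)\Delta\rceil)$$
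splits for some $e\ge1$. It is *sharply $F$-pure* if this holds locally. When $\Delta=0$ one omits "sharply".

A complex pair is of *dense $\mathbf P$ type* if, for a model over a finitely generated subring $A\subset\mathbb C$, the fibres over a Zariski dense set of closed points have property $\mathbf P$. For the properties above, this does not depend on the model.

### What was known

Hara and Watanabe [HW] proved that a normal $\mathbb Q$-Gorenstein variety of dense $F$-pure type is log canonical (lc). The converse is the Hara–Watanabe conjecture. To my knowledge, the best previous results are the following; see also [TW].

- It holds for klt singularities, by Hara [Ha2] and Mehta–Srinivas [MeS2].
- It holds for surfaces, by Mehta–Srinivas [MeS1] and Hara [Ha1].
- Fujino and Takagi [FT] proved it at an *isolated* non-klt point whose minimal strata have dimension at most two. This covers isolated non-klt points of threefolds.
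- It holds for equations with very general coefficients, by Hernández [He] and Takagi [Ta].
- Takagi [Ta] deduced it from the weak ordinarity conjecture of Mustață and Srinivas [MuS]. That conjecture is open even for curves of genus three, and remains a hypothesis in recent work such as [DW].

There is also a global problem. A normal projective variety $Y$ is of *Calabi–Yau type* if $(Y,B)$ is lc and $K_Y+B\sim_{\mathbb Q}0$ for some $B\ge0$. Answering a question of Schwede and Smith [SS] for surfaces, Gongyo and Takagi [GT] proved that a surface of dense globally $F$-split type is of Calabi–Yau type. They record the converse as open. It was known for varieties of Fano type [SS] and for klt surfaces with $K_Y\sim_{\mathbb Q}0$ [FT].

### What is new

A divisor has *standard coefficients* if they lie in $\{1-1/j: j\ge1\}\cup\{1\}$.

**Theorem A.** *Let $X$ be a normal complex variety of dimension at most three, and let $\Delta$ have standard coefficients. Suppose that $(X,\Delta)$ is lc, or more generally that, locally on $X$, the pair $(X,\Delta+B)$ is lc for some $\mathbb Q$-divisor $B\ge0$. Then $(X,\Delta)$ is of dense sharply $F$-pure type.*

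*In particular, a normal $\mathbb Q$-Gorenstein threefold is lc if and only if it is of dense $F$-pure type.*

**Theorem B.**

1. *A normal projective surface is of Calabi–Yau type if and only if it is of dense globally $F$-split type.*
2. *Let $(Y,B)$ be a projective lc threefold with $K_Y+B\sim_{\mathbb Q}0$. If $(Y,B)$ is not klt, or if $\kappa(-K_Y)\ge1$, then $Y$ is of dense globally $F$-split type.*

**Theorem C.** *Let $(X,\Delta)$ be an lc pair of any dimension, with $m(K_X+\Delta)$ Cartier.*

1. *There is a model with the following property. A reduction of characteristic $p\equiv1\pmod m$ is sharply $F$-pure if and only if it is so at the generic point of the reduction of every lc centre.*
2. *If $\Delta$ has standard coefficients and all lc centres have codimension at most three, then $(X,\Delta)$ is of dense sharply $F$-pure type.*

*Moreover, the Hara–Watanabe conjecture for isolated non-klt points in all dimensions implies the conjecture for all normal $\mathbb Q$-Gorenstein varieties.*

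The last result gives cases of a conjecture of Mustață, Takagi and Watanabe [MTW, Conjecture 3.6].

**Theorem D.** *Let $0\ne f\in\mathbb Q[x_1,\dots,x_n]$ vanish at $0$, and put $c=\operatorname{lct}_0(f)$. Then $\operatorname{fpt}_0(f\bmod p)=c$ for infinitely many $p$ in each of these cases:*

1. *$n=2$ and $c\in\frac14\mathbb Z\cup\frac16\mathbb Z$;*
2. *$f$ is a squarefree binary form of degree $5$, $6$, $8$ or $12$;*
3. *$n=3$ and $c\cdot\operatorname{div}(f)$ has standard coefficients near $0$.*

We do not prove the Hara–Watanabe conjecture for all fourfolds. Applied to cones, it would give infinitely many ordinary primes for every abelian threefold over a number field, which is open.

### Method

The arithmetic idea comes from [CLMPT], which builds on work of Serre, Katz, Ogus [Og] and Sawin. Take the norm of the trace of Frobenius on an eigenspace. Failure of ordinarity makes this integer so divisible by $p$ that the Weil bound leaves only finitely many normalised values. Chebotarev's theorem then shows that such primes are rare. Section 3 adapts this to an eigenspace in the cohomology of a cyclic cover. For elliptic curves, abelian surfaces and K3 surfaces the conclusion is classical; see [Og, JR, BZ].

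This argument controls finitely many varieties. A positive-dimensional lc centre, however, carries a degenerating family of them, whose Hasse invariant has degree growing with $p$. The main new step is Theorem 4.1, which says that one ordinary fibre controls the whole family, including its degenerate fibres. Its proof is a $D$-module version of Igusa's use of the Picard–Fuchs equation to control the zeros of the Hasse invariant. As in [Ha2, MeS2], it also uses Deligne–Illusie.

Section 5 passes from families to singularities through Schwede's $F$-adjunction [Sch] and Kollár's sources [Ko]. Compare [DS] for the link between $F$-adjunction and Hasse invariants.

## 2. Conventions

**Reductions.** We take $A$ smooth over $\mathbb Z$, containing the roots of unity that occur, and enlarge it freely. A *reduction* is the base change to the algebraic closure $k$ of the residue field of a closed point. We write $p$ for its characteristic and $\Lambda$ for the Witt ring of $k$. The map $A\to k$ lifts to $\Lambda$.

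We use standard spreading out for finitely many varieties, morphisms, divisors and coherent sheaves. Thus integrality, normality, smoothness, dimensions, degrees and relations between divisors persist in every reduction. Coherent cohomology along projective morphisms is $A$-flat and commutes with base change from $A$. We may also assume that $p$ exceeds any given bound.

**The Cartier operator.** Let $W/k$ be smooth of pure dimension $n$. The Cartier operator $C:\omega_W\to\omega_W$ is additive, kills exact forms, and satisfies $C(a^p\alpha)=aC(\alpha)$. It extends to rational forms and commutes with separable pullback and with residues. Composing it with the edge map gives
$$\widehat C:H^n_{\rm dR}(W)\to H^0(W,\mathcal H^n(\Omega_W^\bullet))\to H^0(W,\omega_W).$$

If $W$ lifts to $\Lambda/p^2$ and $p>n$, then $F_*\Omega_W^\bullet$ is isomorphic in the derived category to the sum of its shifted cohomology sheaves [DI, Théorème 2.1]. Hence **$\widehat C$ is surjective**. Properness is not needed here.

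**Marked varieties.** Throughout, $G$ is a finite cyclic group and $\chi$ is a faithful character. Superscripts denote eigenspaces. If $p\equiv1\pmod{|G|}$, then Frobenius and Cartier operators preserve eigenspaces.

A *marked variety* $(V,G,\chi)$ is a smooth projective $V$ of pure dimension $d$, with a $G$-action such that $\dim H^0(V,\omega_V)^\chi=1$. In characteristic $p\equiv1\pmod{|G|}$, it is *$\chi$-ordinary* if $C$ is nonzero on this line.

**The Mazur–Ogus theorem.** Let $V$ be smooth projective of relative dimension $d$ over the Witt ring of a perfect field, with free Hodge cohomology. Let $\Phi$ be the crystalline Frobenius on $H=H^d_{\rm dR}(V)$, and put $H_i=\{v\in H:\Phi v\in p^iH\}$.

By [BO, Theorem 8.26], the reduction of $H_i$ modulo $p$ is the Hodge filtration $\mathrm{Fil}^i$. The reduction of $p^{-i}\Phi(H_i)$ is the image of $H^d(\tau_{\le i}\Omega^\bullet)$. With Nakayama's lemma, this gives two facts.

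- **(MO1)** If $p\equiv 1\pmod{|G|}$ and an eigenspace $H^\psi$ lies in $\mathrm{Fil}^a$, then $\Phi(H^\psi)\subset p^aH^\psi$.
- **(MO2)** The operator $p^d\Phi^{-1}$ preserves $H$, and its reduction modulo $p$ has the same kernel as $\widehat C$.

For (MO2), take $i=d$ and $i=d-1$.

## 3. The norm of a Frobenius trace

Let $(V,G,\chi)$ be a connected complex marked variety of dimension $d$. The eigenspaces $H^d(V,\mathbb C)^\psi$ for faithful $\psi$ are Galois conjugate, so they have a common dimension $N\ge1$.

Let $a(\psi)$ and $b(\psi)$ be the least and greatest $i$ with $H^{d-i}(V,\Omega^i)^\psi\neq0$. Define the *width* of $V$ by
$$w=\sum_{\psi\text{ faithful}}\bigl(b(\psi)-a(\psi)\bigr).$$

**Proposition 3.1.** *Take finitely many connected marked varieties of width at most $2$, and an integer $m$ divisible by the orders of their groups. Then the closed points of $\operatorname{Spec}A$ at which $p\equiv1\pmod m$ and all these varieties are $\chi$-ordinary form a dense set.*

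*Proof.* We may assume that the eigenspaces of Hodge cohomology are free over $A$. Any nonempty open subset of $\operatorname{Spec}A$ receives a map from $\operatorname{Spec}\mathcal O_L[1/M]$, for some number field $L\supset\mu_m$ and some $M$. Specialising along this map preserves the equivariant Hodge numbers.

A density-one set of primes pulls back to a density-one set in any finite extension. So it suffices to treat one $V$ over $L$, and to show that it is $\chi$-ordinary at a density-one set of primes after a finite extension of $L$. We consider only good primes $\mathfrak p$ of degree one with $p$ large. These have density one and satisfy $p\equiv1\pmod m$.

*The invariant.* Let $e$ be the number of faithful characters, and put
$$t_\psi=\operatorname{tr}\bigl(\Phi\mid H^d_{\rm cris}(V_{\mathfrak p}/\mathbb Z_p)^\psi\bigr),\qquad T_{\mathfrak p}=\prod_{\psi\text{ faithful}}t_\psi .$$
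Fix a prime $\ell\equiv1\pmod m$ and a place of $L$ above it. Let $H_\ell=H^d(V_{\bar L},\mathbb Q_\ell)$.

For $g\in G$, the trace of $g\Phi$ on $H^d$ is rational and equals the corresponding $\ell$-adic trace [KaM, Theorem 2]. Hence $t_\psi$ lies in $\mathbb Q(\mu_{|G|})$ and is the trace of geometric Frobenius on $H_\ell^\psi$. Also $T_{\mathfrak p}$ is the norm of $t_\chi$. By the Weil conjectures,
$$T_{\mathfrak p}\in\mathbb Z,\qquad |T_{\mathfrak p}|\le N^ep^{de/2}. \tag{3.1}$$

*Divisibility.* Serre duality gives $b(\psi)=d-a(\psi^{-1})$, so $\sum_\psi a(\psi)=(de-w)/2$. By (MO1), $p^{a(\psi)}$ divides $t_\psi$ in $\mathbb Z_p$.

We have $a(\chi^{-1})=0$. Modulo $p$, the trace $t_{\chi^{-1}}$ is the scalar by which Frobenius acts on the line $H^d(V_{\mathfrak p},\mathcal O)^{\chi^{-1}}$. This action is dual to $C$ on $H^0(V_{\mathfrak p},\omega)^\chi$. So if $V_{\mathfrak p}$ is not $\chi$-ordinary, then
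$$v_p(T_{\mathfrak p})\ge\frac{de-w}{2}+1\ge\frac{de}2. \tag{3.2}$$
In that case $T_{\mathfrak p}^2/p^{de}$ is an integer between $0$ and $N^{2e}$.

*Chebotarev.* Let $\mathbb G$ be the Zariski closure of the Galois image on $H_\ell\oplus\mathbb Q_\ell(-1)$. Extend $L$ so that $\mathbb G$ is connected. Let $\nu$ be the character of $\mathbb G$ on the last summand. The regular class function
$$\beta(h)=\nu(h)^{-de}\prod_{\psi\text{ faithful}}\operatorname{tr}(h\mid H_\ell^\psi)^2$$
takes the value $T_{\mathfrak p}^2/p^{de}$ at Frobenius.

Suppose $\beta$ is nonconstant. Then the Frobenius elements of the non-ordinary primes lie in a proper closed conjugation-stable subvariety of $\mathbb G$. Such primes have density zero [Se, §§5.2, 6.2].

Suppose $\beta$ is constant. Its value is $\beta(1)=N^{2e}$, so equality holds in (3.1). Each Frobenius therefore has a single eigenvalue on each $H_\ell^\psi$. By density, so does every Galois element.

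Thus Galois acts unipotently on $\operatorname{End}(H_\ell^\psi)$, and $H_\ell^\psi$ has a single Hodge–Tate weight. The equivariant Hodge–Tate decomposition [Fa] gives $w=0$. For $p>N$ we have $v_p(T_{\mathfrak p})=de/2$, so the first inequality in (3.2) fails. All these primes are therefore $\chi$-ordinary. ∎

**Lemma 3.2.** *The width is at most $2$ in each of these cases:*

1. *$d\le2$ and $h^0(V,\omega_V)=1$;*
2. *$d\le1$ and $|G|\in\{1,2,3,4,6\}$.*

*Proof.* In case 2 there are at most two faithful characters, and each contributes at most $1$.

In case 1, the claim is clear if $d=0$ or $|G|\le2$. Otherwise $\chi\ne\chi^{-1}$. Type $(d,0)$ occurs only for $\chi$, and type $(0,d)$ only for $\chi^{-1}$. These two characters contribute at most $1$ each, and the others contribute $0$. ∎

## 4. From one fibre to the whole family

**Theorem 4.1.** *Let $Z=\operatorname{Spec}R$ be an integral complex affine variety. Let $f:W\to Z$ be projective, with $W$ smooth of pure dimension $n$ and every component dominating $Z$. Let $G$ act on $W$ over $Z$. Suppose that the $R$-module $H^0(W,\omega_W)^\chi$ has rank one, and fix a nonzero element $s$ of it.*

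*Then there are a dense open $Z^\circ\subset Z$, over which the fibres are marked varieties, and a model with the following property. For every reduction with $p\equiv1\pmod{|G|}$, these conditions are equivalent:*

1. *$C$ is nonzero on $H^0(W_k,\omega)^\chi$;*
2. *the fibre $W_z$ is $\chi$-ordinary for some $z\in Z^\circ(k)$;*
3. *$C(R_k\,s)=H^0(W_k,\omega)^\chi$.*

### Step 1. The direct image $D$-module

Embed $Z$ in $\mathbb A^r$ with coordinates $x_i$. Put $f_i=f^*x_i$ and $d=n-\dim Z$. Choose $g\in\mathbb C[x]$ so that, with $Z^\circ=Z\cap\{g\ne0\}$ and $W^\circ=f^{-1}(Z^\circ)$:

- $Z^\circ$ is nonempty and smooth, and $f$ is smooth over it;
- $H^0(W^\circ,\omega_{W^\circ/Z^\circ})^\chi$ is free on one generator $\lambda$.

Let $H=H^d_{\rm dR}(W^\circ/Z^\circ)^\chi$, with its Gauss–Manin connection $\nabla$.

Let $D=\mathbb C\langle x_i,\partial_i\rangle$ be the Weyl algebra. The direct image of the right $D$-module $\omega_W$ is computed by the complex $\mathcal K=\Omega_W^\bullet[\partial_1,\dots,\partial_r]$ with differential
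$$\alpha\otimes P\longmapsto d\alpha\otimes P+\sum_i (df_i\wedge\alpha)\otimes\partial_iP .$$
The right action of $D$ is
$$(\alpha\otimes P)\partial_i=\alpha\otimes P\partial_i,\qquad(\alpha\otimes P)x_i=f_i\alpha\otimes P+\alpha\otimes P_i,$$
where $P_i$ is the derivative of the polynomial $P$ with respect to $\partial_i$. Put
$$M^i=\mathbb H^{n+i}(W,\mathcal K),\qquad M^\circ=\mathbb H^n(W^\circ,\mathcal K)^\chi=(M^0)^\chi[1/g].$$

Let $\eta\in H^2_{\rm dR}(W)$ be the class of an $f$-ample line bundle. We use two standard facts.

**(D1)** Each $M^i$ is a semisimple $D$-module of finite length, and $\eta^i:M^{-i}\to M^i$ is bijective for $i\ge0$. These are the decomposition and relative hard Lefschetz theorems [BBD, 6.2.5, 6.2.10], read through the Riemann–Hilbert correspondence. See also [Sa, Théorème 5.3.1].

**(D2)** Wedge product gives a map $j:\omega_{Z^\circ}\otimes H\to M^\circ$. It identifies $M^\circ$ with the direct image of the Gauss–Manin module under the closed embedding $Z^\circ\hookrightarrow\{g\ne0\}$. Hence
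$$M^\circ=j(\omega_{Z^\circ}\otimes H)\cdot\mathbb C[\partial], \tag{4.1}$$
and Kashiwara's equivalence gives $\operatorname{End}_D(M^\circ)=\operatorname{End}_\nabla(H)$. See [HTT, §§1.5–1.6].

Call this algebra $\mathcal E$. Let $M'$ be the image of $(M^0)^\chi$ in $M^\circ$. It is semisimple and meets every nonzero $D$-submodule of $M^\circ=M'[1/g]$. So $M'$ is the socle of $M^\circ$, and
$$\mathcal E=\operatorname{End}_D(M')=\prod_i\operatorname{End}(U_i)$$
for finitely many finite-dimensional vector spaces $U_i$.

The form $s\otimes1$ defines an element $\bar s\in M'$. By semisimplicity, there is an idempotent $\varepsilon\in\mathcal E$ with
$$\bar sD=\varepsilon M'. \tag{4.2}$$

Finally, let $Q$ be a smooth projective compactification of $W^\circ\times_{Z^\circ}W^\circ$. A class in $H^{2d}_{\rm dR}(Q)$ acts on $H^d$ of each fibre as a correspondence. Projecting to the $\chi$-part gives a linear map
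$$\rho:H^{2d}_{\rm dR}(Q)\to\mathcal E.$$
It is surjective, because every monodromy-invariant class on $W_z\times W_z$ comes from $Q$ [De2, Théorème 4.1.1].

### Step 2. The model

The complex $\mathcal K$ makes sense over $A$. Filter its term of degree $a$ by requiring $\partial$-degree at most $l+a$. The associated graded complex is $\Omega^\bullet[\partial]$ with differential $\sum_i df_i\wedge\partial_i$. Since $f$ is projective, its hypercohomology is finite over the commutative ring $A[x,\partial]$.

It follows that each $M_A^i$ is finitely generated over the Noetherian ring $D_A$. Applying generic freeness to its associated graded module, we may assume it is $A$-flat. Formation of these modules then commutes with base change. The same holds for $W^\circ$ over $D_A[1/g]$.

All the modules in Step 1 are thus finitely presented over their respective rings. After enlarging $A$, we may assume the following.

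- The maps $\eta^i:M_A^{-i}\to M_A^i$ are bijective.
- The algebra $\mathcal E_A=\prod\operatorname{End}_A(U_{i,A})$, with each $U_{i,A}$ free, acts on $M_A^\circ$ and $H_A$ compatibly with $j$. It preserves $M'_A$.
- Equations (4.1) and (4.2) hold over $A$, and $\rho$ surjects onto $\mathcal E_A$.
- The relative Hodge and de Rham cohomology of $W_A^\circ/Z_A^\circ$ is locally free and commutes with base change.
- Each factor of $\mathcal E_A$ cuts out a summand of $H_A$ of constant positive rank. So $\mathcal E$ acts faithfully on every fibre of $H$.

Fix a reduction with $p\equiv1\pmod{|G|}$, and a lift $A\to\Lambda$. Write $M_k'$ for the image of $(M_k^0)^\chi$ in $M_k^\circ$.

### Step 3. The Cartier operator is surjective on $M^0$

Setting all $\partial_i=0$ gives a map of complexes $\mathcal K\to\Omega^\bullet$. Composing with $\widehat C$ gives compatible maps
$$\kappa:M_k^0\to H^0(W_k,\omega),\qquad\kappa^\circ:M_k^\circ\to H^0(W_k^\circ,\omega).$$
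Both kill all elements of the form $v\partial_i$. We claim that $\kappa$ is surjective.

Put $E=R\Gamma(W_k,\mathcal K)[n]$, an object of $D^b(k[\partial])$. Deligne's criterion [De1, Théorème 1.5] says that a bounded complex with a degree-two endomorphism satisfying hard Lefschetz is the sum of its shifted cohomology objects. By Step 2 it applies to $E$.

So for $i\ge0$ we can choose maps $\iota_i:M_k^{-i}[i]\to E$ inducing the identity on $H^{-i}$. The maps $\iota_i$ and $\eta^i\iota_i$ together give an isomorphism
$$\bigoplus_{i\ge0}M_k^{-i}[i]\ \oplus\ \bigoplus_{i\ge1}M_k^{-i}[-i]\ \xrightarrow{\ \sim\ }\ E .$$

Apply $\otimes^L_{k[\partial]}k$ and take $H^0$. The right side becomes $H^n_{\rm dR}(W_k)$. In the first sum, the terms with $i>0$ lie in negative degrees and contribute nothing. The image of the second sum consists of multiples of $\eta$. Therefore
$$H^n_{\rm dR}(W_k)=\operatorname{im}(M_k^0)+\eta\cdot H^{n-2}_{\rm dR}(W_k).$$

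The class $\eta$ vanishes Zariski locally, so $\widehat C$ kills the second summand. Since $\widehat C$ is surjective, so is $\kappa$.

Regard $H^0(W_k,\omega)$ as a subspace of $H^0(W_k^\circ,\omega)$. Using $D_k=k[x]+\sum_iD_k\partial_i$, we obtain
$$\kappa^\circ(M_k')=H^0(W_k,\omega)^\chi,\qquad\kappa^\circ(\bar sD_k)=C(R_k\,s). \tag{4.3}$$

### Step 4. The relative Cartier operator

The relative edge map, followed by the relative Cartier isomorphism, sends $v\in H_k$ to $\gamma(v)\,F^*\lambda$, where
$$\gamma:H_k\to\mathcal O(Z_k^\circ)$$
is $\mathcal O(Z_k^\circ)$-linear. This construction commutes with passage to fibres. So $\gamma(v)$ vanishes at $z$ exactly when $\widehat C(v|_{W_z})=0$.

Take relative étale coordinates $y$ and write $\lambda=b\,dy$. Locally, $v$ is represented by $\gamma(v)\,b^p(y_1\cdots y_d)^{p-1}dy$. Hence, for $\alpha\in\omega_{Z^\circ_k}$,
$$\kappa^\circ\bigl(j(\alpha\otimes v)\bigr)=C_{Z^\circ}\bigl(\gamma(v)\alpha\bigr)\wedge\lambda. \tag{4.4}$$

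Take $v=\lambda$. We see that $C$ is nonzero on $H^0(W_k^\circ,\omega)^\chi$ if and only if $\gamma(\lambda)\neq0$, which is condition 2.

Every element of this torsion-free rank-one module is carried into $R_ks$ by a nonzero $p$-th power in $R_k$. So conditions 1 and 2 are both equivalent to $C(R_ks)\ne0$. Condition 3 clearly implies them.

### Step 5. The Cartier operator factors through one simple summand

**Claim.** *There is a rank-one idempotent $e$ in one factor of $\mathcal E_k$ such that $\gamma\circ(1-e)=0$.*

Lift each $z\in Z^\circ(k)$ to a $\Lambda$-point. Let $H_z$ be the corresponding fibre of $H$, with crystalline Frobenius $\Phi_z$. Frobenius commutes with pullback and cup product, and multiplies the top class of $W_z$ by $p^d$. Hence on $H_z[1/p]$ we have
$$\rho(\Phi_Q\zeta)=p^d\,\Phi_z\,\rho(\zeta)\,\Phi_z^{-1}\qquad\bigl(\zeta\in H^{2d}_{\rm dR}(Q_\Lambda)\bigr).$$
The map $\rho$ is surjective, and $\mathcal E_\Lambda$ acts faithfully on $H_z$. So conjugation by $\Phi_z$ induces a semilinear automorphism of $\mathcal E_\Lambda[1/p]$ that is **independent of $z$**. Let $\theta$ be its inverse.

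The automorphism $\theta$ permutes the factors, say by $i\mapsto i'$. By Skolem–Noether, on the $i$-th factor it is conjugation by a semilinear isomorphism
$$\beta_i:U_{i,\Lambda}[1/p]\to U_{i',\Lambda}[1/p].$$
Scale $\beta_i$ by a power of $p$ so that it is integral and nonzero modulo $p$. These maps do not depend on $z$.

As an $\mathcal E_\Lambda$-module, $H_z=\bigoplus_iU_{i,\Lambda}\otimes N_{i,z}$ for free $\Lambda$-modules $N_{i,z}$. The operator $\Psi_z=p^d\Phi_z^{-1}$ satisfies $\Psi_za=\theta(a)\Psi_z$ for $a\in\mathcal E_\Lambda$. It therefore has the form
$$\Psi_z=\bigoplus_i\beta_i\otimes\nu_{i,z},$$
with semilinear maps $\nu_{i,z}:N_{i,z}[1/p]\to N_{i',z}[1/p]$.

By (MO2), $\Psi_z$ is integral. Since each $\beta_i$ has a unit entry, each $\nu_{i,z}$ is integral. By (MO2) and the surjectivity of $\widehat C$ on $W_z$, the reduction of $\Psi_z$ has rank one. Writing bars for reduction modulo $p$, we get
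$$\sum_i\operatorname{rank}(\bar\beta_i)\operatorname{rank}(\bar\nu_{i,z})=1.$$
So exactly one index $i(z)$ has $\bar\nu_{i(z),z}\ne0$, and $\bar\beta_{i(z)}$ has rank one.

Since $Z_k^\circ$ is irreducible, some index $i$ equals $i(z)$ for a Zariski dense set of $z$. Let $e\in\operatorname{End}(U_{i,k})$ be a rank-one idempotent with kernel $\ker\bar\beta_i$. At all these points, $\bar\Psi_z(1-e)=0$. By (MO2), each function $\gamma((1-e)v)$ vanishes on a dense set, and so is zero. This proves the claim.

### Step 6. Conclusion

The idempotent $e$ commutes with $D_k$ and with $j$. By (4.1), (4.4) and the claim, $\kappa^\circ=\kappa^\circ\circ e$ on $M_k^\circ$.

Assume $C(R_ks)\ne0$. Then $\kappa^\circ\circ\varepsilon\ne0$ by (4.2) and (4.3), so $e\varepsilon\ne0$. Since $e\mathcal E_k$ is a minimal right ideal, $e\in e\varepsilon\mathcal E_k$. Therefore
$$H^0(W_k,\omega)^\chi=\kappa^\circ(eM_k')\subset\kappa^\circ(e\varepsilon M_k')=\kappa^\circ(\varepsilon M_k')=C(R_ks).$$
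This is condition 3, and Theorem 4.1 is proved. ∎

## 5. A splitting criterion

In this section $(Y,\Delta)$ is an lc pair, $Y$ is projective over an affine variety, and $m(K_Y+\Delta)\sim0$. Put $R=H^0(Y,\mathcal O_Y)$. Choose a rational $m$-canonical form $\xi$ with $\operatorname{div}\xi+m\Delta=0$.

### Sources and test fibres

Fix a dlt modification of $(Y,\Delta)$ [Ko, 1.34–1.36]. If the pair is dlt, we may use the pair itself. The *strata* are the whole dlt model and its lc centres. We use the following facts about a stratum $S$ [Ko, 4.16–4.19 and 3.45].

- $S$ is normal and carries an effective different $\Delta_S$.
- $(S,\Delta_S)$ is dlt, and its lc centres are the smaller strata contained in $S$.
- The residue $\xi_S$ of $\xi$ satisfies $\operatorname{div}\xi_S+m\Delta_S=0$.
- If $\Delta$ has standard coefficients, so does $\Delta_S$.

Let $Z_S=\operatorname{Spec}R_S$ be the image of $S$ in $\operatorname{Spec}R$. The ring $\widetilde R_S=H^0(S,\mathcal O_S)$ is finite over $R_S$. Call $S$ a *source* if no smaller stratum contained in it has the same image. Its *relative dimension* is $\dim S-\dim Z_S$.

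Let $S$ be a source, and write $\xi_S=u\,\alpha^m$ for a rational top form $\alpha$. Let $S^\sharp$ be the normalisation of $S$ in $\mathbb C(S)[t]/(t^m-u)$. Let $W_S\to S^\sharp$ be a projective $\mu_m$-equivariant resolution. The form $\sigma=t\alpha$ is an eigenform for the tautological character $\chi$.

**Lemma 5.1.** *We have $H^0(W_S,\omega)^\chi=J_S\,\sigma$ for an ideal $J_S\subset\widetilde R_S$. This ideal contains every function vanishing on all smaller strata. In particular, $J_S\cap R_S\neq0$.*

*Proof.* Every rational $\chi$-eigenform is $a\sigma$ with $a\in\mathbb C(S)$. Let $v'$ be the valuation of a prime divisor on $W_S$. It restricts to $qv$, where $v$ is a divisorial valuation of $\mathbb C(S)$ and $q$ is the ramification index. The ramification formula gives
$$v'(a\sigma)+1=q\bigl(v(a)+\operatorname{ld}(v)\bigr), \tag{5.1}$$
where $\operatorname{ld}$ is the log discrepancy of $(S,\Delta_S)$.

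For prime divisors on $S$ we have $\operatorname{ld}(v)\le1$. So regularity of $a\sigma$ forces $a\in\widetilde R_S$. Conversely, if $a\in\widetilde R_S$ vanishes on all lc centres of $(S,\Delta_S)$, the right side of (5.1) is always positive. The last assertion holds because $S$ is a source. ∎

Thus Theorem 4.1 applies to $W_S\to\operatorname{Spec}\widetilde R_S$. Choose a connected component $V_S$ of a general fibre, and let $G_S\subset\mu_m$ be its stabiliser.

The general fibre of $S\to\operatorname{Spec}\widetilde R_S$ is irreducible. So $\mu_m$ permutes the components of the general fibre of $W_S$ transitively. Restriction then identifies the $\chi$-eigenforms on that fibre with the $\chi|_{G_S}$-eigenforms on $V_S$. Hence $V_S$ is a connected marked variety, whose dimension is the relative dimension of $S$. We call it a *test fibre*.

**Lemma 5.2.** *If $\Delta$ has standard coefficients, then $V_S$ resolves a projective variety $V_S'$ with canonical singularities and $K_{V'_S}\sim0$. In particular, $h^0(V_S,\omega)=1$.*

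*Proof.* Over a prime divisor with coefficient $1-1/q$, the cover $S^\sharp\to S$ has ramification index $q$, and $\operatorname{ld}=1/q$. By (5.1), $\sigma$ has order zero there. So, away from the images of the smaller strata, $\sigma$ trivialises $K_{S^\sharp}$ and is regular on $W_S$. Restrict to a general fibre. ∎

### The criterion

Take a reduction with $p\equiv1\pmod m$. Writing $\xi=u\,\alpha^m$, define
$$\varphi(a)=C\bigl(a\,u^{-(p-1)/m}\alpha\bigr)/\alpha\qquad(a\in k(Y)).$$
This does not depend on $\alpha$. It is the map $F_*\mathcal O((p-1)\Delta)\to\mathcal O$ that corresponds by duality to the generator $\xi^{-(p-1)/m}$ of $\mathcal O((1-p)(K_Y+\Delta))$. Likewise, $\varphi^e$ generates the maps $F^e_*\mathcal O((p^e-1)\Delta)\to\mathcal O$ under premultiplication [Sch].

Hence $\varphi(R_k)$ is an ideal of $R_k$, and the pair is split if this ideal is $R_k$. When $Y$ is affine, the ideal cuts out the locus where the pair is not sharply $F$-pure.

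Define $\varphi_S$ from $\xi_S$ in the same way. It preserves $\widetilde R_{S,k}$, and
$$C(a\sigma)=\varphi_S(a)\,\sigma\quad(a\in k(S)),\qquad\varphi(a)|_S=\varphi_S(a|_S)\quad(a\in R_k). \tag{5.2}$$
The first identity follows from $t=t^pu^{-(p-1)/m}$ on $S^\sharp$. For the second, the dlt model is simple normal crossing at the generic point of $S$. There we may take $\alpha$ to be a logarithmic volume form and $u$ a unit, and use that $C$ commutes with residues.

**Theorem 5.3.** *There is a model such that, for every reduction with $p\equiv1\pmod m$:*

1. *if $V_S$ is $\chi$-ordinary, then $\varphi_S$ is nonzero on $\widetilde R_{S,k}$;*
2. *if $\varphi_S$ is nonzero on $\widetilde R_{S,k}$ for every source $S$, then $(Y_k,\Delta_k)$ is split.*

*Proof.* For each source $S$, let $\delta_S$ be the degree of $\operatorname{Frac}\widetilde R_S/\operatorname{Frac}R_S$, and let $\operatorname{Tr}$ be its trace. Choose $0\ne c_S\in J_S\cap R_S$ with $c_S\operatorname{Tr}(\widetilde R_S)\subset R_S$. Also choose generators of the ideal
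$$I_S=\prod_{S'\subsetneq S}I(Z_{S'})\subset R,$$
where an empty product is $R$. Their restrictions lie in $J_S$ by Lemma 5.1.

Spread out these data and invert each $\delta_S$. Apply Theorem 4.1 to each $W_S$ with $s=c_S\sigma$. Assertion 1 follows from that theorem and (5.2).

For assertion 2, let $x$ be a closed point of $\operatorname{Spec}R_k$. Choose $S$ minimal among the strata with $x\in(Z_S)_k$. Then $S$ is a source, and one of the chosen generators $b$ of $I_S$ does not vanish at $x$.

Since $\varphi_S$ is nonzero on $\widetilde R_{S,k}$, it is nonzero on $c_S^p\widetilde R_{S,k}$. So condition 1 of Theorem 4.1 holds. Condition 3 then gives $a\in\widetilde R_{S,k}$ with
$$\varphi_S(c_Sa)=b|_S. \tag{5.3}$$

By (5.2), $\varphi_S$ preserves both $K=\operatorname{Frac}R_{S,k}$ and $\widetilde K=\operatorname{Frac}\widetilde R_{S,k}$. It commutes with the trace (compare [ST]). Indeed, $\widetilde K/K$ is separable, so $\widetilde K$ is additively generated by elements $hy^p$ with $h\in K$ and $y\in\widetilde K$. For these,
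$$\operatorname{Tr}\varphi_S(hy^p)=\varphi_S(h)\operatorname{Tr}(y)=\varphi_S\operatorname{Tr}(hy^p).$$

Taking traces in (5.3) gives $\varphi_S(c_S\operatorname{Tr}a)=\delta_S\,b|_S$. Now $c_S\operatorname{Tr}a$ lies in $R_{S,k}$, so it lifts to some $a'\in R_k$. By (5.2), $\varphi(a')$ does not vanish at $x$. Hence the ideal $\varphi(R_k)$ lies in no maximal ideal. ∎

**Corollary 5.4.** *Take finitely many pairs as in this section, all of whose test fibres have width at most $2$. Then they are simultaneously split over a dense set of closed points, with $p\equiv1$ modulo any prescribed integer.*

*The width condition holds if the coefficients are standard and all sources have relative dimension at most two.*

*Proof.* Combine Proposition 3.1 with Theorem 5.3. The last assertion follows from Lemmas 5.2 and 3.2. ∎

## 6. Proofs of the main theorems

### Proof of Theorem C

Cover $X$ by finitely many affine open sets on which $m(K_X+\Delta)\sim0$, and apply Section 5 to each. The images $Z_S$ are the open set itself and its lc centres.

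If a reduction is sharply $F$-pure at the generic point of $(Z_S)_k$, then $\varphi(R_k)$ does not vanish on $(Z_S)_k$. By (5.2), $\varphi_S$ is then nonzero on $\widetilde R_{S,k}$. The condition at the generic point of $X_k$ is automatic. So Theorem 5.3 gives assertion 1.

The whole dlt model has relative dimension $0$. Every other source has relative dimension at most $\operatorname{codim}Z_S-1$. So Corollary 5.4 gives assertion 2.

For the final statement, assume the conjecture for isolated non-klt points in all dimensions. By [FT], this is equivalent to the following assertion for all $d$: if $V'$ is a projective $d$-fold with rational singularities and $K_{V'}\sim0$, then Frobenius is bijective on $H^d(V',\mathcal O)$ for a dense set of reductions.

Let $X$ be lc. Cover it by finitely many affine open sets admitting index-one covers. These covers are lc with trivial canonical class. The ring of each open set is a direct summand of the ring of its cover, so it suffices to split all the covers simultaneously.

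For the covers we have $m=1$. Apply the assertion above to the product of all the varieties $V'_S$ of Lemma 5.2. By the Künneth formula, rationality of canonical singularities and Serre duality, all test fibres are ordinary over one dense set. Theorem 5.3 finishes the proof. ∎

### Removing an auxiliary boundary

In Theorems A and B, the divisor $B$ has arbitrary coefficients. The next proposition removes it.

**Proposition 6.1.** *Let $Y$ be normal, of dimension at most three, and projective over an affine variety $X$. Let $\Delta$ have standard coefficients and let $B\ge0$. Suppose that $(Y,\Delta+B)$ is lc and $K_Y+\Delta+B\sim_{\mathbb Q}0$. If $Y$ is a projective threefold, assume also that this pair is not klt or that $\kappa(B)\ge1$.*

*Then there is a pair $(T,\Delta_T)$ as in Section 5, with standard coefficients and all sources of relative dimension at most two, with the following property. For a suitable $m$ and every reduction with $p\equiv1\pmod m$, if $(T,\Delta_T)$ is split then so is $(Y,\Delta)$.*

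*Proof.* **Making $B$ semiample.** Let $(Y_1,\Gamma_1)$ be a $\mathbb Q$-factorial dlt modification of $(Y,\Delta+B)$. Let $\Delta_1$ have coefficient $1$ along $\lfloor\Gamma_1\rfloor$ and agree with the strict transform of $\Delta$ elsewhere. Put $B_1=\Gamma_1-\Delta_1\ge0$.

The divisor $B_1$ is supported on the fractional part of $\Gamma_1$. So $(Y_1,\Gamma_1+\epsilon B_1)$ is dlt for small rational $\epsilon>0$. Its log canonical divisor is $\mathbb Q$-linearly equivalent to the effective divisor $\epsilon B_1$.

By the log minimal model program and log abundance in dimension at most three [K+, KMM, Sh], this pair has a $\mathbb Q$-factorial minimal model $Y'$ over $X$ with semiample log canonical divisor. Let $\Delta'$ and $B'$ be the transforms of $\Delta_1$ and $B_1$. Then $(Y',\Delta')$ is dlt with standard coefficients, and $-(K_{Y'}+\Delta')\sim_{\mathbb Q}B'$ is semiample.

Take a common resolution, with maps $q_1$ to $Y_1$ and $q'$ to $Y'$. The pullbacks of $K_{Y_1}+\Gamma_1$ and $K_{Y'}+\Delta'+B'$ agree. Discrepancies do not decrease in the program, so $q_1^*B_1\ge q'^*B'$. Hence
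$$q'^*(K_{Y'}+\Delta')\ge q_1^*(K_{Y_1}+\Delta_1). \tag{6.1}$$

Choose $m$ so that $m\Delta$ is integral, $m(K_{Y_1}+\Delta_1)$ is Cartier, and $\mathcal L=\mathcal O(-m(K_{Y'}+\Delta'))$ is a globally generated line bundle.

Modulo $p\equiv 1\pmod m$, a splitting of $(Y',\Delta')$ is given by a section of $(1-p^e)(K_{Y'}+\Delta')$. By (6.1), this is also a section of $(1-p^e)(K_Y+\Delta)$. It defines the same map on the function field, so it splits $(Y,\Delta)$.

**The pair $(T,\Delta_T)$.** Let $\pi:T=\operatorname{Spec}_{Y'}\bigoplus_{i\ge0}\mathcal L^i\to Y'$, with zero section $T_0$. Put
$$\Delta_T=\pi^*\Delta'+(1-1/m)T_0 .$$
We have $K_T+T_0\sim\pi^*K_{Y'}$ and $\mathcal O(T_0)\simeq\pi^*\mathcal L^{-1}$. Hence $m(K_T+\Delta_T)\sim0$.

Locally the pair is the product of $(Y',\Delta')$ with a klt curve pair. So it is dlt, and its strata are the $\pi^{-1}(S)$ for strata $S$ of $(Y',\Delta')$. Generators of $\mathcal L$ give a closed embedding $T\subset Y'\times\mathbb A^r$, so $T$ is projective over $X\times\mathbb A^r$.

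A splitting of $(T,\Delta_T)$ gives one of $(Y',\Delta')$: include the degree-zero part of the graded algebra, apply the splitting, and project to degree zero.

**The sources.** Each fibre of $\pi^{-1}(S)\to X\times\mathbb A^r$ embeds in a fibre of $S\to X$. So the relative dimension is at most two, except possibly when $S=Y'$ is a projective threefold. Consider that case.

If $\mathcal L$ is nontrivial, a general fibre of $T\to\mathbb A^r$ embeds in a fibre of the nonconstant map $Y'\to\mathbb P^{r-1}$. Its dimension is therefore at most two.

If $\mathcal L$ is trivial, then $\kappa(B_1)=\kappa(B')=0$. If $(Y,\Delta+B)$ were klt, then $Y_1\to Y$ would be small and $\kappa(B)=0$, contrary to the hypothesis. Hence $\lfloor\Delta_1\rfloor\ne0$. By (6.1), $(Y',\Delta')$ has an lc centre $S$. Since $S\times\mathbb A^1$ dominates $\mathbb A^1$, the stratum $T=Y'\times\mathbb A^1$ is not a source. ∎

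### Proof of Theorem A

Cover $X$ by finitely many affine open sets, each carrying a divisor $B\ge0$ with $(X,\Delta+B)$ lc and $K_X+\Delta+B\sim_{\mathbb Q}0$ there. Apply Proposition 6.1 to each open set, and then Corollary 5.4 to the resulting finite collection of pairs. The converse in the last sentence of the theorem is [HW]. ∎

### Proof of Theorem B

Apply Proposition 6.1 with $X$ a point and $\Delta=0$, and then Corollary 5.4. The converse in assertion 1 is the main theorem of [GT]. ∎

### Proof of Theorem D

Let $X$ be an affine neighbourhood of $0$ on which $(X,c\operatorname{div}f)$ is lc. We have $\operatorname{fpt}_0(f\bmod p)\le c$ for all large $p$ [MTW, §3]. So it suffices to show that this pair is of dense sharply $F$-pure type. Case 3 follows from Theorem A.

In case 1, take $m=4$ or $m=6$. Each test fibre has dimension at most one, and the order of its group divides $m$. Lemma 3.2 and Corollary 5.4 apply.

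A squarefree binary form of degree $q\ge3$ has $c=2/q$. So degrees $6$, $8$ and $12$ fall under case 1.

For degree $5$, the blow-up of the origin is a dlt modification. The only positive-dimensional test fibre is the $\mu_5$-cover attached to $(\mathbb P^1,\frac25\sum_{i=1}^5P_i)$. Each faithful eigenspace of its $H^1$ has dimension $3$.

The space of holomorphic $\chi^i$-eigenforms has dimension $5\{2i/5\}-1$, where braces denote the fractional part. For $i=1,2,3,4$ these dimensions are $1,3,0,2$. This is a simple signature in the sense of [CLMPT], and the width is $2$. Corollary 5.4 applies. ∎

## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BO] P. Berthelot, A. Ogus, *Notes on crystalline cohomology*, Princeton, 1978.

[BZ] F. Bogomolov, Yu. Zarhin, *Ordinary reduction of K3 surfaces*, Cent. Eur. J. Math. 7 (2009).

[CLMPT] V. Cantoral Farfán, W. Li, E. Mantovan, R. Pries, Y. Tang, *Positive density of primes of ordinary reduction for abelian varieties of simple signature*, arXiv preprint, August 2025.

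[De1] P. Deligne, *Théorème de Lefschetz et critères de dégénérescence de suites spectrales*, Publ. Math. IHÉS 35 (1968).

[De2] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).

[DS] O. Das, K. Schwede, *The F-different and a canonical bundle formula*, arXiv:1508.07295.

[DW] B. Dirks, J. Witaszek, *F-nilpotence and Hodge filtrations beyond isolated singularities*, arXiv:2609.07804.

[Fa] G. Faltings, *p-adic Hodge theory*, J. Amer. Math. Soc. 1 (1988).

[FT] O. Fujino, S. Takagi, *On the F-purity of isolated log canonical singularities*, Compos. Math. 149 (2013); arXiv:1112.2383.

[GT] Y. Gongyo, S. Takagi, *Surfaces of globally F-regular and F-split type*, Math. Ann. 364 (2016); arXiv:1305.3056.

[Ha1] N. Hara, *Classification of two-dimensional F-regular and F-pure singularities*, Adv. Math. 133 (1998).

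[Ha2] N. Hara, *A characterization of rational singularities in terms of injectivity of Frobenius maps*, Amer. J. Math. 120 (1998).

[He] D. Hernández, *F-purity versus log canonicity for polynomials*, arXiv:1112.2423.

[HTT] R. Hotta, K. Takeuchi, T. Tanisaki, *D-modules, perverse sheaves, and representation theory*, Birkhäuser, 2008.

[HW] N. Hara, K.-i. Watanabe, *F-regular and F-pure rings vs. log terminal and log canonical singularities*, J. Algebraic Geom. 11 (2002).

[JR] K. Joshi, C. S. Rajan, *Frobenius splitting and ordinarity*, Int. Math. Res. Not. (2003).

[K+] J. Kollár et al., *Flips and abundance for algebraic threefolds*, Astérisque 211 (1992).

[KaM] N. Katz, W. Messing, *Some consequences of the Riemann hypothesis for varieties over finite fields*, Invent. Math. 23 (1974).

[KMM] S. Keel, K. Matsuki, J. McKernan, *Log abundance theorem for threefolds*, Duke Math. J. 75 (1994); corrections, 122 (2004).

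[Ko] J. Kollár, *Singularities of the minimal model program*, Cambridge, 2013.

[MeS1] V. Mehta, V. Srinivas, *Normal F-pure surface singularities*, J. Algebra 143 (1991).

[MeS2] V. Mehta, V. Srinivas, *A characterization of rational singularities*, Asian J. Math. 1 (1997).

[MTW] M. Mustață, S. Takagi, K.-i. Watanabe, *F-thresholds and Bernstein–Sato polynomials*, European Congress of Mathematics, EMS, 2005.

[MuS] M. Mustață, V. Srinivas, *Ordinary varieties and the comparison between multiplier ideals and test ideals*, Nagoya Math. J. 204 (2011).

[Og] A. Ogus, *Hodge cycles and crystalline cohomology*, in Lecture Notes in Math. 900, Springer, 1982.

[Sa] M. Saito, *Modules de Hodge polarisables*, Publ. RIMS 24 (1988).

[Sch] K. Schwede, *F-adjunction*, Algebra Number Theory 3 (2009).

[Se] J.-P. Serre, *Lectures on $N_X(p)$*, CRC Press, 2012.

[Sh] V. Shokurov, *3-fold log models*, J. Math. Sci. 81 (1996).

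[SS] K. Schwede, K. Smith, *Globally F-regular and log Fano varieties*, Adv. Math. 224 (2010).

[ST] K. Schwede, K. Tucker, *On the behavior of test ideals under finite morphisms*, J. Algebraic Geom. 23 (2014).

[Ta] S. Takagi, *Adjoint ideals and a correspondence between log canonicity and F-purity*, Algebra Number Theory 7 (2013); arXiv:1105.0072.

[TW] S. Takagi, K.-i. Watanabe, *F-singularities: applications of characteristic p methods to singularity theory*, arXiv:1409.3473.
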